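\documentclass[reqno,11pt]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem*{notation}{Notation}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}\newcommand{\A}{\mathbb A}\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}\newcommand{\f}{\mathbf f}
\newcommand{\rk}{\mathfrak B}\newcommand{\cB}{\mathcal B}\newcommand{\cA}{\mathcal A}
\DeclareMathOperator{\codim}{codim}\DeclareMathOperator{\meas}{meas}

\begin{document}
\title{Prime and almost prime points on complete intersections in the Birch range}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $R$ integral forms of degree $d$ in $n$ variables satisfy Birch's rank
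hypothesis and the usual local conditions. We find the expected order of magnitude
of zeros of size $B$ whose coordinates have no prime factor below $B^{1/C}$ and are
prime with at most $C$ exceptions. Here $C$ is an absolute constant. Schindler and
Sofos obtained $O_{d,R}(\log n/\log\log n)$ in place of $C$ in the exponent, under
a stronger rank hypothesis. Outside a finite set of pairs $(d,R)$ we show that
Birch's hypothesis already implies the Hardy--Littlewood formula for prime zeros.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Consider a system $\f=(f_1,\dots,f_R)$ of forms of degree $d\ge2$ in
$\Z[x_1,\dots,x_n]$. Its Birch rank $\rk(\f)$ is the codimension of the set
$V^*(\f)\subset\C^n$ on which the Jacobian matrix has rank less than $R$.
Birch~\cite{Bi} proved the Hardy--Littlewood formula for the integer zeros of $\f$ when
\begin{equation}\label{birch}
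\rk(\f)>R(R+1)(d-1)2^{d-1}.
\end{equation}
Sarnak's saturation problem asks for a Zariski dense set of zeros whose coordinates
have few prime factors. The customary local assumption is that
\begin{equation}\label{local}
\f\text{ has a non-singular zero in }(0,1)^n\text{, and one in }(\Z_p^\times)^n
\text{ for each prime }p.
\end{equation}

Write $P^-(m)$ for the least prime factor of $m$. Under \eqref{birch} and
\eqref{local}, Magyar and Titichetrakun~\cite{MT} found $\gg B^{n-Rd}(\log B)^{-n}$
zeros in $[1,B]^n$ with $P^-(x_1\cdots x_n)>B^{1/u}$, where $u\ll_{d,R}n^{3/2}$.
Schindler and Sofos~\cite{SS} reduced this to $u\ll_{d,R}n$. Their main theorem gives
\[
u\ll_{d,R}\frac{\log n}{\log\log n}
\]
under further conditions, which include $\rk(\f)>R^2(d^2-1)2^{d-1}$. Rydin
Myerson~\cite{RM2} has since made their argument available for all $d$ and $R$,
with the same dependence on $n$.

The results in the literature on prime zeros need much more than \eqref{birch}. The
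first general one is due to Cook and Magyar~\cite{CM}. Yamagishi~\cite{Ya} treated
one form of rank $\gg d^54^d$, and Liu and Zhao~\cite{LZ} treated non-singular
systems with $n\ge4^{d+2}d^2R^5$; see also Liu and Xie~\cite{LX}. Diao and
Yamagishi~\cite{DY} recently reached $n\ge24d^42^d$ for one non-singular form of
degree $d\ge4$.

\subsection{Summary of the results}
We make $u$ independent of $n$, $d$ and $R$ throughout the range \eqref{birch}, and
we obtain primes for all but finitely many pairs $(d,R)$. Call a closed box
$\cB\subset(0,1)^n$ \emph{admissible} if its interior contains a non-singular real
zero of $\f$.

\begin{theorem}\label{main}
There is an absolute constant $C$ with the following property. Let $d\ge2$ and
$R\ge1$, let $\f$ satisfy \eqref{birch} and \eqref{local}, and let $\cB$ be
admissible. Then, for all large $B$,
\[
\#\left\{x\in\Z^n\cap B\cB:\begin{array}{l}\f(x)=0,\quad P^-(x_1\cdots x_n)>B^{1/C},\\
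\text{at least $n-C$ of the $x_i$ are prime}\end{array}\right\}
\gg\frac{B^{n-Rd}}{(\log B)^n}.
\]
If $d+R\ge C$, the same bound holds with every $x_i$ prime.
\end{theorem}

No smoothness is assumed, so $n$ may be arbitrarily large in terms of $\rk(\f)$. One
expects the last assertion for every $(d,R)$. That would include general quadratic
forms in five prime variables, and we do not prove it. Our value of $C$ is very
large and has not been optimised.

\subsection{Applications to the saturation problem}
Following~\cite{SS}, the \emph{level of saturation} of a projective variety is the
infimum of those $u$ for which the primitive integer points with
$P^-(|x_i|)\ge|x_i|^{1/u}$ for all $x_i\neq0$ are Zariski dense. Let $\Omega$ count
prime factors with multiplicity.

\begin{corollary}\label{sat}
Assume \eqref{birch} and \eqref{local}, and that $\f=0$ defines a geometrically
irreducible variety $V\subset\mathbb P^{n-1}$. Then $V$ has level of saturation at
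most $C$, and its points with $\Omega(x_1\cdots x_n)\le n+C^2$ are Zariski dense.
If $d+R\ge C$, its points with prime coordinates are Zariski dense.
\end{corollary}

The corresponding bound for $\Omega(x_1\cdots x_n)$ in~\cite{SS} is
$O_{d,R}(n\log n/\log\log n)$.

\subsection{Results via large values of exponential sums}
Put $\vartheta(x)=\log x$ for prime $x$, and $\vartheta(x)=0$ otherwise.

\begin{theorem}\label{primes}
There is an absolute constant $C_1$ such that, if $d+R\ge C_1$ and \eqref{birch}
holds, then for every box $\cB\subset(0,1)^n$ and every $A>0$,
\[
\sum_{\substack{x\in\Z^n\cap B\cB\\ \f(x)=0}}\vartheta(x_1)\cdots\vartheta(x_n)
=\mathfrak S\mathfrak JB^{n-Rd}+O_A\big(B^{n-Rd}(\log B)^{-A}\big).
\]
The singular series $\mathfrak S$ and singular integral $\mathfrak J$, defined in
\S\ref{s:sieve}, are positive if \eqref{local} holds and $\cB$ is admissible.
\end{theorem}

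The main input is a sharp $L^1$ bound for exponential sums with an arbitrary bounded
weight on each coordinate. We split the variables into three groups and show that
such a sum is large at few points in each coset of a large finite subgroup of
$(\R/\Z)^R$. To stay within \eqref{birch}, the splitting must lose very little rank,
and must do so for all linear combinations of the $f_i$ at once. This is achieved by
a random partition, analysed through a weighted form of B\'ezout's theorem.

Several ideas come from earlier work. Splitting the variables to remove the weights
is central to \cite{CM} and \cite{LZ}. Lemma~\ref{amplify} iterates the
Hal\'asz--Montgomery duality argument, which Bourgain~\cite{Bo} used for restriction
estimates. Repulsion between large values underlies the work of Rydin
Myerson~\cite{RM1} on integer zeros. Differencing along multiples of a modulus is the
$q$-analogue of van der Corput's method, as in Heath-Brown~\cite{HB}, and iterated
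differencing over unequal ranges is used by Browning and Prendiville~\cite{BP}.
Ranks of random coordinate restrictions were studied by Bri\"et and
Castro-Silva~\cite{BC}.

\subsection{Results via a sieve of bounded dimension}
For the remaining pairs $(d,R)$ we fix prime values for all but boundedly many
coordinates and sieve the others.

\begin{theorem}\label{rough}
The first assertion of Theorem~\ref{main} holds with $C$ replaced by a constant
$C(d,R)$ depending only on $d$ and $R$.
\end{theorem}

\begin{notation}
We put $r=\rk(\f)$, $K=r/2^{d-1}$, $[n]=\{1,\dots,n\}$, $\T=\R/\Z$ and
$e(t)=e^{2\pi it}$. For a vector $x$, $|x|$ is the supremum norm and $\|x\|$ is the
distance to the nearest integer vector. The symbol $\E$ denotes an average and
$\partial_h$ a directional derivative. Given $X\subset[n]$ we write $x=(y,z)$, where
$y$ consists of the coordinates in $X$, and we put $\f_X(y)=\f(y,0)$. The parameter
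$B$ is large, and $A$ is an arbitrarily large constant. Implied constants may depend
on $\f$, $\cB$ and $A$.
\end{notation}

\section{Splitting the variables}

A \emph{cone} is a non-empty closed subset of affine space that is stable under
scaling. All its components contain the origin. Hence codimension is subadditive for
intersections of cones, and does not increase when a cone is pulled back by a linear
map.

\subsection{Weighted ranks}
Let $Y\subset(\A^n)^m$ be closed, over an algebraically closed field. We define its
\emph{profiles} recursively. If $m=0$, the empty tuple is a profile when
$Y\ne\emptyset$. If $m\ge1$, then $(c_1,c')\in\{0,\dots,n\}^m$ is a profile when
\begin{equation}\label{stratum}
\{h\in\A^n:\ c'\text{ is a profile of the fibre }Y_h\}
\end{equation}
is non-empty and has dimension at least $n-c_1$. The sets \eqref{stratum} are
constructible, of complexity bounded in terms of that of $Y$.

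For $b\in\A^R$ and $X\subset[n]$ put
\[
\Psi_i(b;h_1,\dots,h_{d-1})=\partial_i\partial_{h_1}\cdots\partial_{h_{d-1}}(b\cdot\f),
\qquad Y_X(b)=\{h\in(\A^n)^{d-1}:\Psi_i(b;h)=0\ \ (i\in X)\}.
\]
We use two systems of weights, indexed by $s\in\{1,2\}$, namely
$w_l=\max\{1,d+1-s-l\}$ for $1\le l\le d-1$. They are $(d-1,\dots,2,1)$ and
$(d-2,\dots,2,1,1)$. Define, over $\C$,
\[
\rho_s(X)=\min\Big\{\sum_{l=1}^{d-1}w_lc_l:\ c\text{ is a profile of }Y_X(b)
\text{ for some }b\ne0\Big\}.
\]
The assertion $\rho_s(X)\le a$ is a first-order sentence in the language of fields.
So $\rho_s(X)$ has the same value over $\overline{\mathbb F}_p$ for all large $p$.

\begin{lemma}\label{random}
Let $X$ contain each $i\in[n]$ independently with probability $\delta$. Put
$\Sigma_1=1/3$ and $\Sigma_2=15/56$. Then
\[
\Pr\big(\rho_s(X)\le a\big)\le2^{(s+1)(a+dR)}(1-\delta+\delta\Sigma_s)^r .
\]
\end{lemma}

\begin{proof}
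Put $\xi=2^{-s-1}$ and $w_0=d$, so that $\sum_{l=0}^{d-1}\xi^{w_l}\le\Sigma_s$. Let
$Z$ be an irreducible subvariety of $W=\A^R\times(\A^n)^{d-1}$ over $\overline\Q$.
The class of its closure in $\mathbb P^R\times(\mathbb P^n)^{d-1}$ is a polynomial
with non-negative integer coefficients in the hyperplane classes
$\eta_0,\dots,\eta_{d-1}$. Let $\mu(Z)$ be its value at $\eta_l=\xi^{w_l}$. Each
$\Psi_i$ is linear in each of $b,h_1,\dots,h_{d-1}$. So if $\Psi_i$ does not vanish
on $Z$, B\'ezout's theorem gives
\begin{equation}\label{bezout}
\sum_{Z'}\mu(Z')\le\Sigma_s\,\mu(Z),
\end{equation}
where $Z'$ runs over the components of $Z\cap\{\Psi_i=0\}$. Next, let $\pi_l$ be the
projection to $(b,h_1,\dots,h_l)$, and define $e_l$ by
$\codim\pi_l(Z)=e_0+\dots+e_l$. Choose general linear spaces of dimensions
$e_0,e_1,\dots$ in the successive factors. Their product meets $Z$, so the monomial
$\prod\eta_l^{e_l}$ occurs in the class of $Z$. Thus
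\begin{equation}\label{lowermu}
\mu(Z)\ge\xi^{w_0e_0+\dots+w_{d-1}e_{d-1}}.
\end{equation}

We construct a list of pairs $(Z,t)$, with repetitions allowed, starting from
$(W,0)$. For $i=1,\dots,n$ in turn, treat each pair as follows. If $\Psi_i$ vanishes
on $Z$, keep the pair. Otherwise replace it by the pairs $(Z',t)$, with $Z'$ as in
\eqref{bezout}, if $i\in X$, and by $(Z,t+1)$ if $i\notin X$. Put
\[
\zeta=(1-\delta+\delta\Sigma_s)^{-1}\ge1,\qquad
\Phi=\sum_{(Z,t)}\mu(Z)\zeta^{t+\codim Z}.
\]
Initially $\Phi=1$, and by \eqref{bezout} no step increases its expectation. The
varieties in the final list cover the common zeros of the $\Psi_i$ with $i\in X$.

Suppose that $b\in\C^R\setminus\{0\}$ and that $Y_X(b)$ has a profile $c$ with
$\sum w_lc_l\le a$. Choose $h_1,h_2,\dots$ successively as generic points of
components of largest dimension of the sets \eqref{stratum}. This gives
$h\in Y_X(b)$ such that $h_l$ has transcendence degree at least $n-c_l$ over
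$\overline\Q(b,h_1,\dots,h_{l-1})$. Take a pair $(Z,t)$ in the final list with
$(b,h)\in Z$. Then $\codim\pi_l(Z)\le R+c_1+\dots+c_l$ for all $l$. The weights are
non-increasing, so \eqref{lowermu} and partial summation give
$\mu(Z)\ge\xi^{a+dR}$.

The fibre $Z_b$ is a cone of codimension at most $\codim Z$ in $(\A^n)^{d-1}$, and
all but at most $t$ of the $\Psi_i$ vanish on it. Impose the remaining equations and
restrict to $h_1=\dots=h_{d-1}$. We obtain a cone in $\A^n$ of codimension at most
$t+\codim Z$ on which $\nabla(b\cdot\f)=0$. It lies in $V^*(\f)$, whence
$t+\codim Z\ge r$. Therefore $\Phi\ge\xi^{a+dR}\zeta^r$, and Markov's inequality
proves the lemma.
\end{proof}

\begin{corollary}\label{three}
If $r\ge4000dR$, there is a partition $[n]=X_1\sqcup X_2\sqcup X_3$ with
\[
\rho_1(X_1)\ge0.34r,\qquad\rho_2(X_2)\ge0.175r,\qquad\rho_2(X_3)\ge0.003r.
\]
\end{corollary}

\begin{proof}
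Assign the indices independently, with probabilities $0.57$, $0.42$ and $0.01$. Each of
\[
4^{0.34}\cdot0.62,\qquad8^{0.175}\cdot0.6925,\qquad8^{0.003}(1-0.41/56)
\]
is less than $0.999$. So the probability of failure is at most
$3\cdot8^{dR}\cdot0.999^r<1$.
\end{proof}

\subsection{Two further selections of variables}

\begin{lemma}\label{greedy}
For each $k\ge1$ there is a partition $[n]=X_1\sqcup\dots\sqcup X_k$ such that every
cone $\{x:\partial_if_1(x)=0\ (i\in X_j)\}$ has codimension at least
$\lfloor r/k\rfloor$.
\end{lemma}

\begin{proof}
As a function of the index set, this codimension is subadditive, grows by at most
one when an index is added, and is at least $r$ for $[n]$. We may therefore remove
successively $k-1$ sets for which it equals $\lfloor r/k\rfloor$, and let $X_k$ be
the remainder.
\end{proof}

The second half of the next proof follows an idea of Draisma and Karam~\cite{DK}.

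\begin{lemma}\label{core}
If $1\le r_0\le\rk(\f)$, there is a set $X\subset[n]$, of size bounded in terms of
$d$, $R$ and $r_0$ only, with $\rk(\f_X)\ge r_0$.
\end{lemma}

\begin{proof}
Put $m=r_0+R$, and let $U$ run over the complex $n\times m$ matrices. Fix
$t\in\C^m\setminus\{0\}$. We claim that $t\in V^*(\f\circ U)$ is a condition of
codimension at least $r_0$ on $U$. By a change of basis take $t=(1,0,\dots,0)$, and
write $U=(x\,|\,U')$. The condition $x\in V^*(\f)$ has codimension at least $r_0$.
For any other $x$, the map $U'\mapsto\nabla\f(x)U'$ is onto the space of
$R\times(m-1)$ matrices, in which those of rank less than $R$ have codimension
$m-R=r_0$. This proves the claim. Counting dimensions, we get
$\rk(\f\circ U)\ge r_0$ for general $U$.

By semicontinuity, the systems in $m$ variables with Birch rank less than $r_0$ form
a closed set. It is defined by polynomials of degree at most some $D=D(d,R,r_0)$.
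For one of them, say $G$, the function $U\mapsto G(\f\circ U)$ is a non-zero
polynomial of degree at most $dD$. Let $X$ index the rows of $U$ that occur in one
of its monomials, so $|X|\le dD$. The polynomial stays non-zero when the other rows
are set to zero. Thus $\rk(\f_X\circ U)\ge r_0$ for some $|X|\times m$ matrix $U$.
Finally $U^{-1}V^*(\f_X)\subset V^*(\f_X\circ U)$, so $\rk(\f_X)\ge r_0$.
\end{proof}

\section{A mean value estimate with arbitrary weights}

Let $a_1,\dots,a_n:\Z\to\C$ be supported on $[1,B]$, with $|a_i|\le1$. Define
\[
S(\alpha)=B^{-n}\sum_{x\in\Z^n}a_1(x_1)\cdots a_n(x_n)e(\alpha\cdot\f(x)),\qquad
E(\lambda)=\{\alpha\in\T^R:|S(\alpha)|\ge\lambda\}.
\]
All estimates in this section are uniform in the $a_i$.

\begin{theorem}\label{mean}
If \eqref{birch} holds and $d+R$ exceeds a suitable absolute constant, then
\[
\int_{\T^R}|S(\alpha)|\,d\alpha\ll B^{-Rd}\Big(B^{-1}+\sup_\alpha|S(\alpha)|\Big)^{1/250}.
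\]
\end{theorem}

\subsection{Removing the weights}
Fix a smooth $\omega:\R\to[0,1]$ that is supported on $[-1,2]$ and equals $1$ on
$[0,1]$. Let $\nu$ denote the measure $B^{-1}\omega(x/B)$ on $\Z$, and also its
powers. For $X\subset[n]$ and $s\in\{1,2\}$ put
\[
T_s(X;\alpha,\alpha')=\max_{|v|\le3B}\Big(\int\Big|\int
e\big(\alpha\cdot\f(y,z)-\alpha'\cdot\f(y,z+v)\big)\,d\nu(y)\Big|^s d\nu(z)\Big)^{1/s},
\]
where $v$ is an integer vector. Note that $T_2\ll T_1^{1/2}$.

\begin{lemma}\label{amplify}
Let $[n]=X_1\sqcup\dots\sqcup X_k$, and let $c>0$ be small in terms of $n$ and $k$.
Let $\lambda>0$. Suppose that $\cA\subset E(\lambda)$ has $M$ elements and that, for
all distinct $\alpha,\alpha'\in\cA$,
\[
T_1(X_1;\alpha,\alpha')\le c\lambda^2,\qquad
T_2(X_j;\alpha,\alpha')\le cM^{j-1}\lambda^2\quad(2\le j\le k).
\]
Then $M^k\lambda^2\ll_k1$.
\end{lemma}

\begin{proof}
Let $S_j(\alpha;\cdot)$ be the function of the variables in $X_1\cup\dots\cup X_j$
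obtained by integrating $e(\alpha\cdot\f(x))$ against $a_i(x_i)\,d\nu(x_i)$ in every
other variable. Put $g_j(\alpha)=\int|S_j|^2d\nu$. Then $g_0=|S|^2$ and $g_k\ll1$.
We claim that, for $\cA'\subset\cA$ and $1\le j\le k$,
\begin{equation}\label{dual}
\Big(\sum_{\alpha\in\cA'}g_{j-1}(\alpha)^{1/2}\Big)^2\ll
\sum_{\alpha\in\cA'}g_j(\alpha)+|\cA'|^2cM^{j-1}\lambda^2.
\end{equation}
Write $x=(u,y,t)$, where $y$ consists of the variables in $X_j$ and $u$ of those in
the earlier groups. By duality there are functions $\psi_\alpha(u)$ of norm one in
$L^2(\nu)$ with
\[
g_{j-1}(\alpha)^{1/2}=\int U_\alpha(y)\prod_{i\in X_j}a_i(y_i)\,d\nu(y),\qquad
U_\alpha(y)=\int\psi_\alpha(u)S_j(\alpha;u,y)\,d\nu(u).
\]
By Cauchy's inequality the left side of \eqref{dual} is
$\ll\sum_{\alpha,\alpha'}|\int U_\alpha\overline{U_{\alpha'}}\,d\nu|$. A diagonal
term is at most $g_j(\alpha)$. Any other term is at most
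\[
\int|\psi_\alpha(u)\psi_{\alpha'}(u')|\,\Big|\int
e\big(\alpha\cdot\f(u,y,t)-\alpha'\cdot\f(u',y,t')\big)d\nu(y)\Big|\,d\nu(u,t,u',t').
\]
Put $z=(u,t)$ and $z+v=(u',t')$. If $j=1$ then $u$ is absent and this is
$\ll T_1(X_1;\alpha,\alpha')$. In general it is $\ll T_2(X_j;\alpha,\alpha')$, by
Cauchy's inequality. This proves \eqref{dual}.

Suppose that $g_{j-1}\gg M^{j-1}\lambda^2$ on a set $\cA_{j-1}\subset\cA$ of at
least $2^{1-j}M$ points, as holds for $j=1$. Apply \eqref{dual} to the
$\lceil|\cA_{j-1}|/2\rceil$ points of $\cA_{j-1}$ at which $g_j$ is smallest. Since
$c$ is small, $g_j\gg M^j\lambda^2$ at one of them, and hence on at least half of
$\cA_{j-1}$. The lemma follows on reaching $j=k$.
\end{proof}

We shall use van der Corput's inequality in the following form. Let $F$ be supported
on $|x|\ll B$ in $\Z^n$, let $m$ be a positive integer, and let $1\le H\le B/m$.
Averaging over shifts by $mh$ and applying Cauchy's inequality gives
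\begin{equation}\label{vdc}
\Big|B^{-n}\sum_xF(x)\Big|^2\ll
\E_{|h|\le H}\,c(h)\,B^{-n}\sum_xF(x+mh)\overline{F(x)},
\end{equation}
where the coefficients $c(h)\in[0,1]$ do not depend on $F$.

\subsection{Large values on cosets of a finite group}

\begin{lemma}\label{grid}
Let $2\le L\le B^{0.99}$. There is a positive integer $Q\gg B^dL^{-2100}$ such that
\[
T_s(X;\alpha,\alpha')\ll L^{-\rho_s(X)/2^{d-1}}
\]
for all $X$ and $s$, whenever $\alpha\neq\alpha'$ and $Q(\alpha-\alpha')=0$ in $\T^R$.
\end{lemma}

\begin{proof}
Put $H_1=H_d=L$, and $H_l=L^{(d-l)2^{l+1-d}}$ for $1<l<d$. Then
$L^{2^{-d}}\le H_l\le L$ and $\prod H_l\le L^6$. Let $I$ be the set of $l\le d$ with
$H_lL\le B^{0.999}$. Choose distinct primes $p_l\in[B/(2H_l),B/H_l]$ for $l\in I$,
and let $Q$ be their product. These primes are large and exceed $L$. If $l\notin I$
then $H_l>L^{0.009}$ and $B\le L^3$. There are at most $667$ such $l$, so
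$Q\gg B^dL^{-2100}$.

Let $\beta=\alpha-\alpha'$. Choose a prime $p$ dividing the order of $\beta$, taking
$p=p_d$ if this is possible. For $l<d$ put $m_l=p_l$ if $l\in I$ and $p_l\ne p$, and
put $m_l=1$ otherwise. Then $m_lH_l\le B$ and
\[
m_1\cdots m_{d-1}\beta=b/p\quad\text{in }\T^R,\qquad b\in\Z^R\setminus p\Z^R.
\]
For fixed $v$, the phase in $T_s$ is $\beta\cdot\f(x)$ plus a polynomial of degree
less than $d$. After differencing along $m_1h_1,\dots,m_{d-1}h_{d-1}$ it becomes
$\sum_ix_i\Psi_i(b;h)/p$ modulo $1$, up to a constant. If $p\nmid\Psi_i(b;h)$, then
by Poisson summation a sum over $x_i$ with a weight that is smooth at scale $B$
saves any power of $B/p\ge L^{2^{-d}}$.

We also need a counting principle. A constructible subset of $\A^n$ over
$\overline{\mathbb F}_p$, of bounded complexity and codimension $c_1$, contains a
proportion $O(H^{-c_1})$ of the integer vectors $|h|\le H$, provided $1\le H\le p$.
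Apply this to the sets \eqref{stratum}. For $Y$ of bounded complexity and any
function $\theta\ge0$ we get
\begin{equation}\label{count}
\E_{|h|\le H}\ \max_{c'\text{ profile of }Y_h}\theta(c')\ \ll
\max_{(c_1,c')\text{ profile of }Y}H^{-c_1}\theta(c'),
\end{equation}
where an empty maximum is zero.

\emph{The case $s=1$.} Replace the absolute value in $T_1$ by a unimodular function
of $z$. Apply \eqref{vdc} with $(m_l,H_l)$ for $l=1,\dots,d-1$. The weights remain
smooth in $y$. Hence $T_1\ll N_0+L^{-A}$, where $N_{d-1}$ is the indicator function
of $Y_X(b)$ modulo $p$ and
\begin{equation}\label{nested}
N_{l-1}(h_1,\dots,h_{l-1})=\big(\E_{|h_l|\le H_l}N_l(h_1,\dots,h_l)\big)^{1/2}.
\end{equation}
Repeated use of \eqref{count} gives $N_0\ll\prod_lH_l^{-c_l/2^l}$ for some profile
$c$ of $Y_X(b)$. This suffices, because $H_l^{1/2^l}\ge L^{(d-l)/2^{d-1}}$ for
$1\le l<d$.

\emph{The case $s=2$.} Apply \eqref{vdc} with $(m_1,H_1)$ to the sum over $y$, so
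that $h_1$ is supported on $X$. Integrate over $z$ before taking absolute values,
and carry out the other $d-2$ steps in all variables. The weights are now smooth in
every variable. Thus $T_2^2\ll\E_{h_1}N_1(h_1)+L^{-A}$, where \eqref{nested} holds
for $l\ge2$ and $N_{d-1}$ now indicates that $p\mid\Psi_i(b;h)$ for all $i\in[n]$.

By concavity we may move $\E_{h_1}$ inside all the square roots. We have
$\E_{h_1}N_{d-1}\ll L^{-\varrho}$, where $\varrho$ is the rank modulo $p$ of
\[
\big(\partial_i\partial_j\partial_{h_2}\cdots\partial_{h_{d-1}}(b\cdot\f)\big)_{i\in X,\ j\in[n]}.
\]
Since row rank equals column rank, $\varrho$ is also the codimension of the fibre of
$Y_X(b)$ obtained by fixing its first $d-2$ vectors to be $h_2,\dots,h_{d-1}$. So
\eqref{count} gives, for some profile $c$ of $Y_X(b)$,
\[
T_2\ll L^{-c_{d-1}/2^{d-1}}\prod_{l=2}^{d-1}H_l^{-c_{l-1}/2^l}+L^{-A}
\ll L^{-\rho_2(X)/2^{d-1}}.\qedhere
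\]
\end{proof}

\begin{proposition}\label{large}
If $K\ge10^7R$ and $B^{-0.167K}\le\lambda\le1$, then
$\meas E(\lambda)\ll B^{-Rd}\lambda^{-0.996}$.
\end{proposition}

\begin{proof}
By monotonicity we may assume that $\lambda$ is below a small constant. As
$r\ge dK$, Corollary~\ref{three} provides a partition. Put
$L=\lambda^{-5.9/K}\le B^{0.99}$ and $M=\lceil\lambda^{-0.992}\rceil$, and take $Q$
from Lemma~\ref{grid}. For distinct points in one coset of $Q^{-1}\Z^R/\Z^R$ we have
\[
T_1(X_1)\ll\lambda^{2.006},\qquad T_2(X_2)\ll\lambda^{1.0325},\qquad
T_2(X_3)\ll\lambda^{0.0177}.
\]
These are small compared with $\lambda^2$, $M\lambda^2\ge\lambda^{1.008}$ and
$M^2\lambda^2\ge\lambda^{0.016}$ respectively, while $M^3\lambda^2$ is large. By
Lemma~\ref{amplify}, no coset contains $M$ points of $E(\lambda)$. Hence
\[
\meas E(\lambda)\le MQ^{-R}\ll B^{-Rd}\lambda^{-0.992-5.9\cdot2100R/K}
\le B^{-Rd}\lambda^{-0.996}.\qedhere
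\]
\end{proof}

\subsection{Systems with few equations}
For small $R$ the range of $\lambda$ above is too short. We supplement it by choosing
the multipliers $m_l$ in terms of $\alpha$ and $\alpha'$, which saves a positive
proportion of the differencing steps.

\begin{proposition}\label{few}
If $R\le10$, $r\ge2^d$ and $d$ exceeds a suitable absolute constant, then
$\meas E(B^{-Rd-1})\le B^{-0.999d}$.
\end{proposition}

\begin{proof}
Put $\epsilon=10^{-7}$, $k=3\cdot10^8$, $J=\lfloor\epsilon d\rfloor\ge2$ and $t=d-J$.
Take a prime $p\in[B^\epsilon,2B^\epsilon]$, and put $N=\lfloor B/p\rfloor$ and
$\Delta=B^{-3\epsilon d}$. Call $(\alpha,\alpha')$ \emph{good} if there are integers
$1\le m_1,\dots,m_t\le N$ whose product $m$ satisfies
\begin{equation}\label{good}
\|m\alpha-(p^{-2},0,\dots,0)\|\le\Delta,\qquad\|m\alpha'\|\le\Delta.
\end{equation}

\emph{Good pairs.} Let $X$ be one of the $k$ sets in Lemma~\ref{greedy}, and put
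$a=\lfloor r/k\rfloor\ge2^{d-1}/k$. We claim that $T_1(X;\alpha,\alpha')^{2^t}\ll p^{-a}$
for a good pair. Replace the absolute value by a unimodular function of $z$, and
apply \eqref{vdc} with $(m_l,p)$ for $l=1,\dots,t$. By Cauchy's inequality,
$T_1^{2^t}$ is bounded by the average over $|h_1|,\dots,|h_t|\le p$ of the modulus of
the differenced sum. The $t$-fold difference of $\f$ equals $mP(x)$, where
$P=(P_1,\dots,P_R)$ has integer coefficients and degree at most $J$. Its part of
degree $J$ is $\partial_{h_1}\cdots\partial_{h_t}\f$, and its derivatives of order
$j$ are $O(p^tB^{J-j})$ for $|x|\ll B$. Since $\Delta p^tB^J\ll1$, \eqref{good} shows
that the differenced phase is, modulo $1$, the sum of $P_1(x)/p^2$ and a function
whose derivatives of order $j$ are $O(B^{-j})$. We absorb this function into the
smooth weight.

Fix $z$ and split $y$ into classes modulo $p$. We have
\[
P_1(y+py',z)\equiv P_1(y,z)+py'\cdot\nabla_yP_1(y,z)\pmod{p^2}.
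\]
By Poisson summation in $y'$, a class with $\nabla_yP_1\not\equiv0\pmod p$ saves any
power of $B/p^2$. It remains to show that $\nabla_yP_1(x)\equiv0$ for a proportion
$O(p^{-a})$ of all $(h,x)$ modulo $p$. Consider the cone
\[
Y'=\{(h,x):\partial_i\partial_{h_1}\cdots\partial_{h_t}f_1(x)=0\ \ (i\in X)\}.
\]
Restriction to $h_1=\dots=h_t=x$ shows that $\codim Y'\ge a$, and this persists
modulo large $p$. For fixed $h$, the points at infinity of $\{\nabla_yP_1=0\}$ lie in
the projectivisation of $Y'_h$. Hence $\{\nabla_yP_1=0\}$ has dimension at most
$\dim Y'_h$. Sorting the $h$ according to $\dim Y'_h$ gives $O(p^{\dim Y'})$
solutions, which proves the claim. Consequently, for large $d$, good pairs satisfy
\begin{equation}\label{tiny}
T_1(X;\alpha,\alpha'),\ T_2(X;\alpha,\alpha')\ll B^{-\epsilon2^{J-2}/k}\le B^{-23d}.
\end{equation}

\emph{The other pairs.} Suppose that $\gamma=(\alpha,\alpha')$ is not good. Take a
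smooth non-negative bump function of width $\Delta$ on $\T^{2R}$, centred at
$(p^{-2},0,\dots,0)$. It vanishes at every point $m_1\cdots m_t\gamma$, and its
Fourier coefficients beyond $\Delta^{-2}$ are negligible. So there is
$u\in\Z^{2R}$, with $0<|u|\le\Delta^{-2}$, such that $\theta=u\cdot\gamma$ satisfies
\begin{equation}\label{biased}
|\E_{m_1,\dots,m_t\le N}\,e(\theta m_1\cdots m_t)|\gg\Delta^{4R}.
\end{equation}
Put $D=\Delta^{-9R}$. Dirichlet's theorem gives a reduced fraction $a'/q$ with
$q\le N^t/D$ and $|q\theta-a'|\le DN^{-t}$. Group the $m_l$ into two products, with
$\lfloor t/2\rfloor$ and $\lceil t/2\rceil$ factors. By the divisor bound and
Vinogradov's bilinear estimate \cite[Ch.~13]{IK}, the left side of \eqref{biased} is
at most
\[
B^{o(1)}\big(q^{-1}+N^{-\lfloor t/2\rfloor}+qN^{-t}\big)^{1/2}.
\]
As $N^{\lfloor t/2\rfloor}\ge D$, this forces $q\le D$. Thus the non-zero vector
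$(v,v')=qu$ satisfies
\begin{equation}\label{relation}
|v|,|v'|\le\Delta^{-11R},\qquad\|v\cdot\alpha+v'\cdot\alpha'\|\le DN^{-t}.
\end{equation}

\emph{Conclusion.} Suppose that $\meas E(\lambda)>B^{-0.999d}$, where
$\lambda=B^{-Rd-1}$. Put $M=\lceil B^{\epsilon d}\rceil$ and $\alpha_0=0$. Choose
$\alpha_1,\dots,\alpha_M\in E(\lambda)$ in turn, so that no pair
$(\alpha_j,\alpha_i)$ with $0\le i<j$ satisfies \eqref{relation} with $v\ne0$. This
is possible, because the set excluded at any stage has measure
\[
\ll M\Delta^{-22R^2}DN^{-t}\ll B^{-d+96R^2\epsilon d}=o(B^{-0.999d}).
\]
The conditions with $i=0$ also rule out relations with $v=0$ and $v'\neq0$. Hence
$\alpha_1,\dots,\alpha_M$ are distinct, and every ordered pair of two of them is
good. Since $\lambda^2\ge B^{-22d}$, \eqref{tiny} and Lemma~\ref{amplify} give
$M^k\lambda^2\ll1$. But $M^k\ge B^{30d}$, a contradiction.
\end{proof}

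\begin{proof}[Proof of Theorem~\ref{mean}]
We have $K>R(R+1)(d-1)\ge10^7R$ and
\[
\int_{\T^R}|S(\alpha)|\,d\alpha=\int_0^{\sup|S|}\meas E(\lambda)\,d\lambda.
\]
Put $\lambda_0=B^{-0.167K}$. By Proposition~\ref{large}, the range
$\lambda\ge\lambda_0$ contributes $O(B^{-Rd}\sup|S|^{0.004})$.

If $R\ge11$, then $0.167K>2.004R(d-1)\ge1.002Rd$. The remaining range therefore
contributes at most $\lambda_0\le B^{-Rd-0.004}$.

If $R\le10$, then $d$ is large. By Proposition~\ref{few}, the remaining range
contributes at most $B^{-Rd-1}+\lambda_0B^{-0.999d}$. For every positive integer $R$
one has $0.167R(R+1)\ge R-0.998$. Hence, for large $d$,
\[
0.167K+0.999d>(R-0.998)(d-1)+0.999d\ge Rd+1.\qedhere
\]
\end{proof}

\section{Proof of Theorems~\ref{primes} and~\ref{rough}}\label{s:sieve}

\subsection{A level of distribution result}
Let $X\subset[n]$ have $\kappa$ elements, and suppose that $\f_X$ satisfies
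\eqref{birch}. Let $\cB'\subset(0,1)^\kappa$ be a box, and let $z\in\Z^{n-\kappa}$
with $|z|\le B$. All estimates below are uniform in $z$, and $\delta\in(0,1)$ depends
only on $d$, $R$ and $\kappa$. For $|\zeta|\le1$ and an open and closed set
$\mathcal C_p\subset\Z_p^\kappa$ put
\begin{gather*}
I(\gamma;\zeta)=\int_{\cB'}e(\gamma\cdot\f(u,\zeta))\,du,\qquad
\mathfrak J(\zeta)=\int_{\R^R}I(\gamma;\zeta)\,d\gamma,\\
\sigma_p(\mathcal C_p)=\lim_{l\to\infty}p^{lR}\meas\{y\in\mathcal C_p:p^l\mid\f(y,z)\}.
\end{gather*}
Write $\sigma_p=\sigma_p(\Z_p^\kappa)$ and
$\sigma_p^\times=\sigma_p((\Z_p^\times)^\kappa)$.

We quote three bounds of Birch \cite[Lemmas 4.3, 4.4, 5.2 and 5.4]{Bi}. They are
proved by Weyl differencing, so they are unaffected by terms of degree less than
$d$. Let $\theta=1/(4R+6)$. Let $\mathfrak M$ be the union of the arcs
$|\alpha-a/q|\le B^{\theta-d}$ with $q\le B^\theta$ and $\gcd(a,q)=1$. Then
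\begin{gather}
\int_{\T^R\setminus\mathfrak M}\ \sup_{\deg g<d}\Big|\sum_{y\in B\cB'}
e(\alpha\cdot\f_X(y)+g(y))\Big|\,d\alpha\ll B^{\kappa-Rd-\delta},\label{minor}\\
\E_{y\bmod q}\,e\Big(\frac{a\cdot\f_X(y)+g(y)}q\Big)\ll q^{-R-1-\delta},\qquad
I(\gamma;\zeta)\ll(1+|\gamma|)^{-R-1-\delta}.\label{complete}
\end{gather}
The polynomial $g$ is real in \eqref{minor}. In \eqref{complete} it is integral of
degree less than $d$, and $q$ is any modulus with $\gcd(a,q)=1$.

\begin{lemma}\label{level}
Let $\mathcal C\subset\Z^\kappa$ be periodic modulo $k$ and defined by conditions
$y\in\mathcal C_p$, where $\mathcal C_p=\Z_p^\kappa$ for $p\nmid k$. Then
\[
\#\{y\in\mathcal C\cap B\cB':\f(y,z)=0\}=B^{\kappa-Rd}\mathfrak J(z/B)
\prod_p\sigma_p(\mathcal C_p)+O(k^{\kappa+1}B^{\kappa-Rd-\delta}).
\]
Moreover,
\begin{equation}\label{densities}
\sigma_p=1+O(p^{-1-\delta}),\qquad\sigma_p^\times=(1-1/p)^\kappa+O(p^{-1-\delta}).
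\end{equation}
\end{lemma}

\begin{proof}
Consider first one class $y\equiv c\pmod k$. Its indicator function is an average of
linear phases, and $\f(y,z)-\f_X(y)$ has degree less than $d$ in $y$. So
\eqref{minor} bounds the minor arcs. Put
\[
G(a/q)=\E_{y\bmod kq}\,1_{y\equiv c\ (\mathrm{mod}\ k)}\,e(a\cdot\f(y,z)/q).
\]
Each linear phase contributes to $G(a/q)$ either zero or a sum of the shape in
\eqref{complete}. Hence $G(a/q)\ll q^{-R-1-\delta}$, uniformly in $k$. On
$\mathfrak M$, splitting into classes modulo $kq$ shows that the exponential sum at
$a/q+\beta$ is
\[
B^\kappa G(a/q)I(B^d\beta;z/B)+O(kB^{\kappa-1+2\theta}).
\]
As $\meas\mathfrak M\ll B^{(2R+1)\theta-Rd}$, the error integrates to
$O(kB^{\kappa-Rd-1/2})$. Complete the series and the integral using
\eqref{complete}, and sum over the at most $k^\kappa$ classes in $\mathcal C$. The
singular series factorises by the Chinese remainder theorem. This gives the first
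assertion, after decreasing $\delta$.

Let $\mathcal C_p$ be the set on which $j$ specified coordinates are divisible by
$p$. Its indicator function is again an average of linear phases. In the series for
$\sigma_p(\mathcal C_p)$ the term $q=1$ is $p^{-j}$, and the terms $q=p^l$ contribute
$\ll\sum_{l\ge1}p^{-l(1+\delta)}$. Inclusion and exclusion gives \eqref{densities}.
\end{proof}

By \eqref{complete}, $\mathfrak J(\zeta)$ is continuous in $\zeta$. It is the value
at $0$ of the continuous density of the image of Lebesgue measure on $\cB'$ under
$\f(\cdot,\zeta)$. So it is non-negative, and it is positive if $\f(\cdot,\zeta)$ has
a non-singular zero in the interior of $\cB'$. Likewise $\sigma_p^\times$ extends to
a continuous function of $z\in\Z_p^{n-\kappa}$. By Hensel's lemma it is positive if
$\f(\cdot,z)$ has a non-singular zero in $(\Z_p^\times)^\kappa$.

\subsection{Using the fundamental lemma}

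\begin{lemma}\label{sieve}
There is $c=c(d,R,\kappa)>0$ with the following property. Let $w=B^{1/u}$ be large,
with $u\ge1/c$. The number of $y\in\Z^\kappa\cap B\cB'$ with $\f(y,z)=0$ and
$P^-(y_1\cdots y_\kappa)\ge w$ is
\[
\big(1+\varepsilon+O(w^{-\delta})\big)B^{\kappa-Rd}\mathfrak J(z/B)
\prod_{p<w}\sigma_p^\times+O(B^{\kappa-Rd-\delta/2}),\qquad
|\varepsilon|\le c^{-1}e^{-cu}.
\]
\end{lemma}

\begin{proof}
By \eqref{densities}, $g(p)=1-\sigma_p^\times/\sigma_p$ equals
$\kappa/p+O(p^{-1-\delta})$ for large $p$. Fix $p_0$, independent of $z$, such that
$\sigma_p>0$ and $0\le g(p)<1$ for $p>p_0$, and
\[
\prod_{w_1\le p<w_2}(1-g(p))^{-1}\le2\Big(\frac{\log w_2}{\log w_1}\Big)^\kappa
\qquad(p_0<w_1<w_2).
\]
Take the zeros $y$ for which $y_1\cdots y_\kappa$ has no prime factor up to $p_0$,
and sift this product by the primes in $(p_0,w)$. By Lemma~\ref{level}, the sieve has
density function $g$, and the remainder for a squarefree modulus $k$ is
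$O(k^{\kappa+1}B^{\kappa-Rd-\delta})$. Up to the level $D=B^{\delta/(2\kappa+4)}$ the
remainders sum to $O(B^{\kappa-Rd-\delta/2})$. When $D\ge w^{9\kappa+1}$, the
fundamental lemma \cite[Lemma~6.8]{FI} gives the expected main term with relative
error at most $2^{10}e^{9\kappa-\log D/\log w}$. Finally,
$\prod_{p\ge w}\sigma_p=1+O(w^{-\delta})$.
\end{proof}

\subsection{Using the Cram\'er model}
Put $w=\exp((\log B)^{1/10})$ and
\[
\Lambda^\sharp(x)=\prod_{p<w}\frac p{p-1}1_{p\nmid x}.
\]
Uniformly for intervals $I\subset[1,B]$ and real polynomials $\phi$ of degree at
most $d$, one has
\begin{equation}\label{TT}
\sum_{x\in I}(\vartheta(x)-\Lambda^\sharp(x))e(\phi(x))\ll B(\log B)^{-A}.
\end{equation}
This follows from work of Tao and Ter\"av\"ainen~\cite{TT}. Prime powers are
negligible, and their Theorem~2.7 gives the bound for
$\Lambda-\Lambda_{\mathrm{Siegel}}$. Their Theorem~2.5, together with Siegel's
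theorem, gives
$\|\Lambda_{\mathrm{Siegel}}-\Lambda^\sharp\|_{U^{d+1}[B]}\ll(\log B)^{-A}$, and this
norm controls the normalised sums in question.

\begin{proof}[Proof of Theorem~\ref{primes}]
Replace $\vartheta$ by $\Lambda^\sharp$ one coordinate at a time. Both functions are
$O(\log B)$. Each replacement therefore changes the count by
$O(B^n(\log B)^n\int|S|)$, for a sum $S$ as in Theorem~\ref{mean}. One of its weights
$a_i$ is a bounded multiple of $(\vartheta-\Lambda^\sharp)1_I/\log B$. Fixing the
other variables and using \eqref{TT}, we get $\sup|S|\ll(\log B)^{-A}$. By
Theorem~\ref{mean} the total change is $O(B^{n-Rd}(\log B)^{n-A/250})$, which is
acceptable because $A$ is arbitrary.

The count with weights $\Lambda^\sharp$ is given by Lemma~\ref{sieve}, with $X=[n]$,
$\cB'=\cB$ and $u=(\log B)^{9/10}$. In view of \eqref{densities}, this proves the
formula with
\[
\mathfrak S=\prod_p(1-1/p)^{-n}\sigma_p^\times
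\]
and with $\mathfrak J$ as above, the variable $\zeta$ being absent. The product
converges absolutely, so positivity follows from the remarks after
Lemma~\ref{level}.
\end{proof}

\subsection{Sieving a bounded number of coordinates}

\begin{proof}[Proof of Theorem~\ref{rough}]
By Lemma~\ref{core} there is a set $X$, of size $\kappa$ bounded in terms of $d$ and
$R$, such that $\f_X$ satisfies \eqref{birch}. Write $\cB=\cB'\times\cB''$
accordingly. Let $\Gamma\subset\A^n$ be the cone on which $\nabla_y\f$ has rank less
than $R$. Its restriction to $z=0$ is $V^*(\f_X)$, so $\dim\Gamma<n-R$.

Near a non-singular real or $p$-adic zero, the zeros of $\f$ form a manifold of
dimension $n-R$, which cannot lie in $\Gamma$. Hence $\f$ has a zero outside $\Gamma$
in the interior of $\cB$, and one in $(\Z_p^\times)^n$ for each $p$. We now use the
remarks after Lemma~\ref{level} for the real place and the small primes, and
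\eqref{densities} for the large primes. They provide a fixed box
$\cB_0\subset\cB''$ with non-empty interior, a fixed modulus $W$, and a vector $z_0$
with coordinates coprime to $W$, such that
\[
\mathfrak J(z/B)\prod_{p<w}\sigma_p^\times\gg(\log w)^{-\kappa}
\qquad\text{whenever }z\in B\cB_0\text{ and }z\equiv z_0\ (\mathrm{mod}\ W).
\]

By the prime number theorem in progressions, there are $\gg(B/\log B)^{n-\kappa}$
such $z$ with prime coordinates. Choose $u\ge2$, depending only on $d$ and $R$, so
large that Lemma~\ref{sieve} applies with $|\varepsilon|\le1/2$. Each $z$ then gives
$\gg B^{\kappa-Rd}(\log B)^{-\kappa}$ zeros $(y,z)\in B\cB$ with
$P^-(y_1\cdots y_\kappa)\ge B^{1/u}$. The coordinates of $z$ are primes $\gg B$. So
any $C(d,R)$ exceeding $u$ and the bound for $\kappa$ has the required property.
\end{proof}

\section{Proof of Theorem~\ref{main} and Corollary~\ref{sat}}

Let $C$ be the largest of $2$, $C_1$ and the finitely many numbers $C(d,R)$ with
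$d+R<C_1$. If $d+R\ge C_1$, Theorem~\ref{primes} gives $\gg B^{n-Rd}(\log B)^{-n}$
zeros in $B\cB$ with prime coordinates, and these coordinates are $\gg B$. If
$d+R<C_1$, we apply Theorem~\ref{rough}. This proves Theorem~\ref{main}.

A coordinate of a zero counted in Theorem~\ref{main} has fewer than $C$ prime
factors, so $\Omega(x_1\cdots x_n)\le n+C^2$. Also $P^-(x_i)\ge x_i^{1/C}$. Both
properties survive division by $\gcd(x_1,\dots,x_n)$. Suppose that a form $G$
vanishes at all these zeros, for every admissible $\cB$ and all large $B$. By
shrinking $\cB$ we see that $G$ vanishes at every non-singular zero of $\f$ in
$(0,1)^n$. These points are Zariski dense in the irreducible variety $V$, so $G$
vanishes on $V$. The same argument applies to the prime zeros when $d+R\ge C$. This
proves Corollary~\ref{sat}.

\begin{thebibliography}{RM2}
\bibitem[Bi]{Bi} B. J. Birch, \emph{Forms in many variables}, Proc. Roy. Soc. London
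Ser. A \textbf{265} (1962), 245--263.
\bibitem[Bo]{Bo} J. Bourgain, \emph{On $\Lambda(p)$-subsets of squares}, Israel J.
Math. \textbf{67} (1989), 291--311.
\bibitem[BC]{BC} J. Bri\"et and D. Castro-Silva, \emph{Random restrictions of
high-rank tensors and polynomial maps}, arXiv:2212.13728.
\bibitem[BP]{BP} T. D. Browning and S. M. Prendiville, \emph{Improvements in Birch's
theorem on forms in many variables}, J. Reine Angew. Math. \textbf{731} (2017), 203--234.
\bibitem[CM]{CM} B. Cook and \'A. Magyar, \emph{Diophantine equations in the primes},
Invent. Math. \textbf{198} (2014), 701--737.
\bibitem[DY]{DY} Y. Diao and S. Yamagishi, \emph{Prime points on smooth
hypersurfaces}, arXiv:2610.09735.
\bibitem[DK]{DK} J. Draisma and T. Karam, \emph{On subtensors of high partition
rank}, arXiv:2303.03485.
\bibitem[FI]{FI} J. Friedlander and H. Iwaniec, \emph{Opera de cribro}, Amer. Math.
Soc., 2010.
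\bibitem[HB]{HB} D. R. Heath-Brown, \emph{The density of rational points on
non-singular hypersurfaces}, Proc. Indian Acad. Sci. Math. Sci. \textbf{104} (1994), 13--29.
\bibitem[IK]{IK} H. Iwaniec and E. Kowalski, \emph{Analytic number theory}, Amer.
Math. Soc., 2004.
\bibitem[LX]{LX} J. Liu and S. Xie, \emph{Multiple Gauss sums}, arXiv:2604.03347.
\bibitem[LZ]{LZ} J. Liu and L. Zhao, \emph{On forms in prime variables},
arXiv:2105.12956.
\bibitem[MT]{MT} \'A. Magyar and T. Titichetrakun, \emph{Almost prime solutions to
diophantine systems of high rank}, arXiv:1607.05773.
\bibitem[RM1]{RM1} S. L. Rydin Myerson, \emph{Quadratic forms and systems of forms in
many variables}, arXiv:1512.06003.
\bibitem[RM2]{RM2} S. L. Rydin Myerson, \emph{Almost-prime points on projective
varieties, and other works}, arXiv:2612.25457.
\bibitem[SS]{SS} D. Schindler and E. Sofos, \emph{Sarnak's saturation problem for
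complete intersections}, arXiv:1705.09133.
\bibitem[TT]{TT} T. Tao and J. Ter\"av\"ainen, \emph{Quantitative bounds for Gowers
uniformity of the M\"obius and von Mangoldt functions}, arXiv:2107.02158.
\bibitem[Ya]{Ya} S. Yamagishi, \emph{Diophantine equations in primes: density of
prime points on affine hypersurfaces}, arXiv:2105.12435.
\end{thebibliography}
\end{document}
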